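\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{Remark}[Theorem]{Remark}}
\newcommand{\D}{{\rm d}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Lf}{\mathcal L^{\rm f}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\title{Arbitrary Primes via Cyclotomic Multiple Zeta Values\\ of a Fixed Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

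\begin{document}
\maketitle

\begin{abstract}
We prove an analog of the Deligne--Ihara freeness conjecture with arbitrary
ramification. For every finite set $S$ of primes, the zeta generators and the
$p$-adic valuations, $p\in S$, generate a free Lie algebra in their action on
motivic cyclotomic multiple zeta values of one explicit level. This follows from
a free product theorem valid at all levels, which also carries sharpness of the
Deligne--Goncharov bound from any odd level to its double. A similar deformation
evaluates all convergent multiple polylogarithms at rational points, and Sun's
series at a dense set of arguments, as cyclotomic multiple zeta values whose level
is explicit and independent of the weight.
\end{abstract}

\section{Introduction}

Many conjectures of Z.-W.~Sun \cite{Sun} concern series built from binomial
coefficients and harmonic numbers $\mathsf H_k^{(r)}:=\sum_{j=1}^kj^{-r}$, such as
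\begin{equation}\label{eq:Sun}
\mathsf S_{m,r}(x):=\sum_{k=0}^\infty\binom{mk}{k}x^k\mathsf H_k^{(r)}.
\end{equation}
Sums of this kind occur in Feynman diagrams \cite{DK}, and are evaluated through
the multiple polylogarithms (MPLs)
\[
\Li_{a_1,\dots,a_n}(z_1,\dots,z_n):=\sum_{\ell_1>\dots>\ell_n>0}\ \prod_{j=1}^n
\frac{z_j^{\ell_j}}{\ell_j^{a_j}}.
\]
Write $\fZ_k(N)$ for the $\Q$-span of the convergent MPLs of weight
$a_1+\dots+a_n=k$ with all $z_j$ in the group $\mu_N$ of $N$-th roots of unity,
and put $\fZ_0(N):=\Q$. Its members are the cyclotomic multiple zeta values (CMZVs)
of weight $k$ and level $N$. Zhou \cite{Zhou} proved, among other things, that
$\mathsf S_{2,r}(1/8)\in\sqrt2\,\fZ_r(8)$ and
$\mathsf S_{2,r}(1/16)\in\sqrt3\,\fZ_r(12)$ for all $r>1$. The useful feature of
such statements is that one level serves in every weight. They rest on special
rational maps, as in Au's work \cite{Au}, and so apply at isolated arguments.

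How much can a single level hold? The motivic form of this question concerns the
graded Lie algebra $\fg(N)$ dual to the motivic CMZVs of level $N$, taken modulo
$2\pi{\rm i}$ and products (see Section~\ref{sec:cor}). Deligne and Goncharov
\cite{DG} present it as a quotient of an explicit free Lie algebra, and thereby
bound $\dim\fZ_k(N)$. We call the level $N$ \emph{sharp} if this presentation has
no relations, so that their bound is the motivic dimension in every weight.
Brown \cite{Brown} settled the Deligne--Ihara conjecture by showing that $\fg(1)$
is free on generators $\sigma_3,\sigma_5,\dots$. Deligne \cite{Deligne} showed that
the levels $2,3,4,8$ are sharp. In particular, $\fg(2)$ is free on these generators
and the $2$-adic valuation. Hirose \cite{Hirose} treated all powers of $2$ and
of $3$. These proofs use $2$-adic or $3$-adic estimates, and prime levels $p\geq5$
are not sharp \cite{Gdih}.

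Our principal results, Theorems~\ref{thm:free} and~\ref{thm:DI} below, hold for
all primes and in all weights. Every proof in this note uses configurations of
points $aq^j$, where $a$ is a root of unity or zero, and compares two values of the
parameter $q$.

In Section~\ref{sec:rat}, we compare $q=0$ with $q=1$. Put
\[
I(x_0;x_1,\dots,x_k;x_{k+1}):=\int_{x_0}^{x_{k+1}}
I(x_0;x_1,\dots,x_{k-1};t)\frac{\D t}{t-x_k},\qquad I(x_0;\,;x_1):=1.
\]
For real $x_j$, we call this integral \emph{admissible} if $x_0\neq x_{k+1}$,
$x_1\neq x_0$, $x_k\neq x_{k+1}$, and no $x_j$ lies strictly between $x_0$
and~$x_{k+1}$. For a finite set $A\subset\Z$, let $N(A)$ be the least common
multiple of the nonzero differences of its elements.

\begin{Theorem}[MPLs at rational points]\label{thm:rat}
Every admissible integral $I(n_0;n_1,\dots,n_k;n_{k+1})$ with entries in a finite
set $A\subset\Z$ belongs to $\fZ_k(N(A))$.
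\end{Theorem}

\begin{Remark}
Let $z_1,\dots,z_n\in\Q^\times$ satisfy $|z_1\cdots z_j|\leq1$ for all $j$, and let
$(a_1,z_1)\neq(1,1)$. Up to sign, $\Li_{a_1,\dots,a_n}(z_1,\dots,z_n)$ is an
admissible integral with entries among $0$, $1$ and the $1/(z_1\cdots z_j)$.
Clearing denominators, we find that it is a CMZV whose level does not depend on
$a_1,\dots,a_n$. For instance,
\[
\Li_k(a/b)\in\fZ_k\bigl(\lcm(a,b,b-a)\bigr),\qquad a,b\in\Z,\quad 0<|a|<b.
\]
Thus $\Li_k(1/7)\in\fZ_k(42)$ for all $k$. The level need not be minimal:
\cite{Au} places $\Li_k(1/4)$ at level~$6$. Rational dilogarithms and roots of unity
were related earlier through the Herglotz function \cite{RZ}. Producing identities
by letting points collide is the method of Hirose--Sato \cite{HS}.
\end{Remark}

\begin{Theorem}[Sun's series at rational points]\label{thm:Sun}\quad
\begin{enumerate}\itemsep=0pt
\item[$(a)$] If $a,b\in\Z$ and $0<4|ab|<(a+b)^2$, then for all $r\in\Z_{>0}$
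\[
\mathsf S_{2,r}\left(\frac{ab}{(a+b)^2}\right)\in
\fZ_r\bigl(\lcm(a,b,a+b,a-b)\bigr).
\]
\item[$(b)$] If $a>b>0$ are integers and $d:=a^2+ab+b^2$, then for all $r\in\Z_{>0}$
\[
\mathsf S_{3,r}\left(\frac{a^2b^2(a+b)^2}{d^3}\right)\in\fZ_r(N(A)),\qquad
A:=\{0,\ d,\ a(a+b),\ b(a+b),\ -ab\}.
\]
\item[$(c)$] Let $x\in\Q$ with $0<|x|<\frac14$. If $\mathsf S_{2,1}(x)$ is a
$\overline\Q$-linear combination of CMZVs of weight one, then either $x$ is one of
the arguments in $(a)$, or $1/x\in\Z$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The arguments in (a) are dense in $(-\frac14,\frac14)$. For example,
$\mathsf S_{2,r}(2/9)\in\fZ_r(6)$, $\mathsf S_{2,r}(3/16)\in\fZ_r(12)$ and
$\mathsf S_{2,r}(6/25)\in\fZ_r(30)$. Zhou's arguments $1/8$ and $1/16$ fall under
the second alternative in (c).
\end{Remark}

In Section~\ref{sec:free}, we compare $q=1$ with $q={\rm e}^{2\pi{\rm i}/p}$.
The weight-one part of $\fg(N)$ consists of the linear forms on the span of the
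numbers $1-b$, $b\in\mu_N\smallsetminus\{1\}$, in $\Q(\mu_N)^\times\otimes\Q$.
Let $v_p\in\fg(N)$ be the $p$-adic valuation, with $v_p(p)=1$. On these numbers it
does not depend on the choice of a prime above $p$. For $L\mid N$, there is a
restriction map $\fg(N)\to\fg(L)$.

\begin{Theorem}[adjoining a prime]\label{thm:free}
Let $L\in\Z_{>0}$, let $p\nmid L$ be a prime, and put $M:=L\cdot\lcm(1,\dots,p)$.
Let $\fh\subset\fg(M)$ be any graded Lie subalgebra that maps injectively to
$\fg(L)$. Then the natural map from the free product
\[
\fh*\Q v_p\longrightarrow\fg(M)
\]
is injective.
\end{Theorem}

\begin{Theorem}[Deligne--Ihara freeness with ramification]\label{thm:DI}\quad
\begin{enumerate}\itemsep=0pt
\item[$(a)$] Let $S$ be a finite set of primes, and put
$M:=\prod_{p\in S}\lcm(1,\dots,p)$. For each odd $k\geq3$, let $\sigma_k\in\fg(M)$
be any element of weight $k$ that does not annihilate the motivic $\zeta(k)$. Then
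\[
v_p\ \ (p\in S),\qquad \sigma_3,\ \sigma_5,\ \sigma_7,\ \dots
\]
freely generate a Lie subalgebra of $\fg(M)$.
\item[$(b)$] If an odd level $L$ is sharp, then so is $2L$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
For $L=1$, part (b) deduces Deligne's theorem on alternating sums from Brown's
theorem. Together with \cite{Hirose}, it also covers the levels $2\cdot3^n$.
\end{Remark}

\begin{Remark}
The free Lie algebra in (a) is a copy of the motivic Lie algebra of $\Z[1/S]$.
So the Hopf algebra of mixed Tate motives over $\Z[1/S]$ is a \emph{quotient} of the
Hopf algebra of motivic CMZVs of level $M$. One would like it to be a
\emph{subalgebra}, so that all periods over $\Z[1/S]$ are CMZVs of one level. We do
not prove this stronger statement. The universality theorem of
Kupers--Rudenko--Sierra \cite{KRS} does not supply it either, since the rational
arguments it uses may depend on the period.
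\end{Remark}

\section{CMZV characterizations at rational points}\label{sec:rat}

\subsection{Recursions and regularized limits}

Put $B_N:=\mu_N\cup\{0\}$. For $0<q<1$, define
\[
G(\beta_1,\dots,\beta_j;q):=\int_0^q\frac{G(\beta_2,\dots,\beta_j;t)\,\D t}{t-\beta_1},
\]
except that a string of $j\geq0$ zeros gives $\log^jq/j!$. Let
\[
\mathcal F_k(N):=\sum_{j=0}^k\fZ_{k-j}(N)\cdot
\Span_\Q\{G(\beta_1,\dots,\beta_j;q)\mid\beta_1,\dots,\beta_j\in B_N\}.
\]
The shuffle product writes every $G(\beta_1,\dots,\beta_j;q)$ as a polynomial in
$\log q$ and $\log(1-q)$, whose coefficients are combinations of words that neither
begin with $1$ nor end with $0$ (see \cite{Panzer}). Moreover,
$\fZ_i(N)\fZ_j(N)\subseteq\fZ_{i+j}(N)$. Hence each $f\in\mathcal F_k(N)$ equals a
polynomial in $\log q$ plus $o(1)$ as $q\to0$, and a polynomial in $\log(1-q)$ plus
$o(1)$ as $q\to1$. The constant terms $\Reg_0f$ and $\Reg_1f$ of these polynomials
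lie in $\fZ_k(N)$.

\begin{Lemma}\label{lem:reg}
If $f'\in\sum_{\beta\in B_N}\frac1{q-\beta}\mathcal F_{k-1}(N)$, and if $\Reg_0f$ or
$\Reg_1f$ lies in $\fZ_k(N)$, then $f\in\mathcal F_k(N)$.
\end{Lemma}

\begin{proof}
The recursion for $G$ gives $f=g+c$ with $g\in\mathcal F_k(N)$ and
$c\in\mathbb C$. Taking the regularized limit at the given endpoint shows that
$c\in\fZ_k(N)$.
\end{proof}

Admissible integrals converge, and are invariant under real affine changes of all
their entries. In a smooth family with a fixed pattern of coinciding entries, they
satisfy \cite{Gmpl,HS}
\begin{multline}\label{eq:dI}
\D I(x_0;x_1,\dots,x_k;x_{k+1})\\
=\sum_{i=1}^kI(x_0;x_1,\dots,\widehat{x_i},\dots,x_k;x_{k+1})
\bigl[\D\log(x_{i+1}-x_i)-\D\log(x_i-x_{i-1})\bigr],
\end{multline}
where $\D\log0:=0$. Deleting $x_i$ can destroy admissibility only if
$x_{i-1}=x_{i+1}$. The bracket then vanishes, and the term is omitted.

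\subsection{Integers as limits of geometric progressions}

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
First consider the admissible integrals
\[
J(s):=I(1;y_1,\dots,y_k;s),\qquad y_j\in\{0,1,s\},\quad 0<s<1.
\]
Send the endpoints to $0$ and $1$ by an affine map. If no $y_j$ is zero, then $J$ is
a constant in $\fZ_k(1)$. Otherwise one of the poles escapes to infinity as
$s\to1$, and $J(s)\to0$. By \eqref{eq:dI}, Lemma~\ref{lem:reg} and induction on $k$,
we obtain $J\in\mathcal F_k(1)$.

After translating and reflecting $A$, we may assume $n_0=0$ and $z:=n_{k+1}>0$.
Put $N:=N(A)$ and
\[
F(q):=I(1;q^{n_1},\dots,q^{n_k};q^z),\qquad 0<q<1.
\]
This integral is admissible. We claim that $F\in\mathcal F_k(N)$. For distinct
$a,b\in A$, we have
\[
\D\log(q^a-q^b)=\min(a,b)\frac{\D q}q+\sum_{\beta\in\mu_{|a-b|}}\frac{\D q}{q-\beta},
\qquad \mu_{|a-b|}\subseteq\mu_N.
\]
So by \eqref{eq:dI}, Lemma~\ref{lem:reg} and induction on $k$, it suffices to show
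that $\Reg_0F\in\fZ_k(1)$.

Let $J(q^z)$ be obtained from $F(q)$ by replacing $q^{n_j}$ with $0$ whenever
$n_j\notin\{0,z\}$. For $q\leq\frac12$ and $q^z\leq t\leq1$, we have
\[
\left|\frac{t}{t-q^n}\right|\leq2q\quad(n<0),\qquad
\left|\frac{t}{t-q^n}-1\right|\leq2q\quad(n>z).
\]
The integrand of $J(q^z)$ has constant sign, and $J(q^z)=O(|\log q|^k)$. Therefore,
as $q\to0$, we have $F(q)=o(1)$ if some $n_j$ is negative, and $F(q)=J(q^z)+o(1)$
otherwise. In both cases $\Reg_0F\in\fZ_k(1)$, which proves the claim.

Finally, affine invariance gives
\[
F(q)=I\left(0;\frac{1-q^{n_1}}{1-q^z},\dots,\frac{1-q^{n_k}}{1-q^z};1\right).
\]
Each pole is identically $0$, identically $1$, or tends to a point
$n_j/z\notin[0,1]$ as $q\to1$. By dominated convergence,
$I(0;n_1,\dots,n_k;z)=\Reg_1F\in\fZ_k(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sun}]
Let $m\in\{2,3\}$, let $x$ be real with $0<|x|<(m-1)^{m-1}/m^m$, and put
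$X(\tau):=\tau^{m-1}(1-\tau)$. The roots $\tau_0,\dots,\tau_{m-1}$ of $X(\tau)=x$
are simple. Exactly one of them, say $\tau_0$, lies in $(\frac{m-1}m,\infty)$,
where $X$ is decreasing. For $\tau$ between $1$ and $\tau_0$, Lagrange inversion
gives
\[
f(X(\tau))=\frac1{m\tau-m+1},\qquad f(x):=\sum_{k=0}^\infty\binom{mk}kx^k.
\]
We sum the formula
$\mathsf H_k^{(r)}=\int_0^1\frac{1-y^k}{1-y}\frac{(-\log y)^{r-1}}{(r-1)!}\D y$ and
substitute $y=X(\tau)/x$, to get
\begin{equation}\label{eq:Sint}
\mathsf S_{m,r}(x)=\int_1^{\tau_0}\frac{f(x)X'(\tau)+\tau^{m-2}}{x-X(\tau)}\,
\frac1{(r-1)!}\left(\int_\tau^{\tau_0}\D\log X\right)^{r-1}\D\tau.
\end{equation}
The numerator of the rational factor has degree less than $m$ and vanishes at
$\tau_0$. If all the roots are rational, this factor is therefore a $\Q$-linear
combination of the $1/(\tau-\tau_j)$ with $j\geq1$. Then \eqref{eq:Sint} is a
$\Q$-linear combination of admissible integrals
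\[
I(1;\tau_j,\beta_2,\dots,\beta_r;\tau_0),\qquad j\geq1,\quad\beta_i\in\{0,1\}.
\]
In (a), the roots are $a/(a+b)$ and $b/(a+b)$. In (b), they are $a(a+b)/d$,
$b(a+b)/d$ and $-ab/d$; being real and distinct, they force $0<x<4/27$. Rescaling
and applying Theorem~\ref{thm:rat} proves (a) and (b).

For (c), write $x=\chi/(1+\chi)^2$ with $|\chi|<1$. If $\chi=b/a$ is rational, we
are in case (a). Otherwise $\chi$ is quadratic with conjugate $1/\chi$. Formula
\eqref{eq:Sint} gives
\[
\mathsf S_{2,1}(x)=-2\,\frac{1+\chi}{1-\chi}\log(1-\chi).
\]
By Baker's theorem \cite[Theorem~2.1]{Baker}, logarithms of algebraic numbers that
are linearly independent over $\Q$ remain so over $\overline\Q$. Hence some positive
power of $1-\chi$ is a product of integral powers of numbers $1-\beta$, with $\beta$
a root of unity. Each $1-\beta$ differs from its conjugates by units, so the same is
true of $1-\chi$. Thus $(1-\chi)/(1-1/\chi)=-\chi$ is a unit, and
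$1/x=\chi+2+1/\chi$ is an integer.
\end{proof}

\section{Free products in cyclotomic Lie algebras}\label{sec:free}

\subsection{Motivic correlators and their fibrations}\label{sec:cor}

Fix $L$, $p$, $M$ as in Theorem~\ref{thm:free}, and put
\[
L':=L\cdot\lcm(1,\dots,p-1),\qquad \zeta:={\rm e}^{2\pi{\rm i}/p},\qquad K:=\Q(\mu_M).
\]
Thus $M=pL'$ and $p\nmid L'$. Let $\mathcal L(K)$ be the graded Lie coalgebra of
mixed Tate motives over $K$. It contains Goncharov's correlators
$\langle x_0,\dots,x_n\rangle$, of weight $n$, for $x_i\in K$. We use the following
facts \cite{CMRR,Gper,Gsym}.

Correlators are cyclically symmetric, satisfy the shuffle relations in
$x_1,\dots,x_n$, and vanish if all entries are equal. For $n\geq2$, they are affine
invariant. For $x_0\neq x_1$, the element $\langle x_0,x_1\rangle$ is the class of
$x_1-x_0$ in $\mathcal L_1(K)=K^\times\otimes\Q$. With indices modulo $n+1$, the
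cobracket is
\begin{equation}\label{eq:cob}
\delta\langle x_0,\dots,x_n\rangle=\sum_{j=0}^n\sum_{i=1}^{n-1}
\langle x_j,x_{j+1},\dots,x_{j+i}\rangle\wedge
\langle x_j,x_{j+i+1},\dots,x_{j+n}\rangle.
\end{equation}
The motivic integral $I(a;x_1,\dots,x_n;b)$ has class
$\langle x_1,\dots,x_n,b\rangle-\langle x_1,\dots,x_n,a\rangle$. If the $x_i^p$ are
not all equal, pullback along $t\mapsto t^p$ gives the distribution relation
\begin{equation}\label{eq:dist}
p\,\langle x_0^p,\dots,x_n^p\rangle=\sum_{j_0,\dots,j_n=0}^{p-1}
\langle\zeta^{j_0}x_0,\dots,\zeta^{j_n}x_n\rangle.
\end{equation}
For $N\mid M$, the correlators with entries in $B_N$ span a Lie subcoalgebra
$\mathcal Z(N)$, which does not depend on $M$. It is the space of motivic CMZVs of
level $N$ modulo $2\pi{\rm i}$ and products, and $\fg(N)$ is its graded dual.

To let the entries depend on $q$, we use the formal Lie coalgebra $\Lf(F)$ of
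Charlton--Matveiakin--Radchenko--Rudenko \cite{CMRR}, for $F=K$ and $F=K(q)$. It is
spanned by formal correlators with the same symmetries and cobracket, and
$\Lf_1(F)=F^\times\otimes\Q$. It has three further properties.
\begin{enumerate}\itemsep=0pt
\item[(F1)] A morphism $\Lf(K)\to\mathcal L(K)$ sends formal correlators to motivic
ones.
\item[(F2)] For $c\in K$, there is a morphism of Lie coalgebras
$\Sp_c\colon\Lf(K(q))\to\Lf(K)$ that is the identity on $\Lf(K)$. On a correlator
whose entries are not all equal, one translates the entries and rescales them by a
power of $q-c$, until their values at $c$ are finite and not all equal. One then
sets $q=c$.
\item[(F3)] An element of $\Lf(K(q))$ of weight $n\geq2$ with zero cobracket lies in
$\Lf(K)$.
\end{enumerate}
Property (F3) follows from the defining relations of $\Lf$, which equate the
specializations at $t=0$ and $t=1$ of a family with zero cobracket: apply them over
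$K(q)$ after substituting $tq$ for $q$.

The next lemma is a version of the fibration algorithm \cite{Panzer} for these
coalgebras.

\begin{Lemma}\label{lem:fib}
Let $a_0,\dots,a_n\in B_L$ and $j_0,\dots,j_n\in\{0,\dots,p-1\}$. Modulo $\Lf(K)$,
the correlator $C:=\langle a_0q^{j_0},\dots,a_nq^{j_n}\rangle$ is a $\Q$-linear
combination of the $\langle b_1,\dots,b_n,q\rangle$ with $b_i\in B_{L'}$.
\end{Lemma}

\begin{proof}
Put $\mathcal C:=\Lf(K)$. Let $\mathcal H$ be spanned by $\mathcal C$ and all the
$\langle b_1,\dots,b_k,q\rangle$ with $b_i\in B_{L'}$. By \eqref{eq:cob}, it is a
Lie subcoalgebra, and the cobracket of $\mathcal H/\mathcal C$ is antisymmetrized
deconcatenation of the word $b_1\cdots b_k$. So the cofree graded Lie coalgebra on
the set $B_{L'}$ maps onto $\mathcal H/\mathcal C$. This map is injective in weight
one, where the cogenerators lie, and is therefore an isomorphism. It follows that
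every cocycle in $\bigwedge^2(\mathcal H/\mathcal C)$ is a cobracket, and that the
kernel of $\delta$ on $\mathcal H/\mathcal C$ lies in weight one.

We show $C\in\mathcal H$ by induction on $n$. For $n=1$, the polynomial
$a_1q^{j_1}-a_0q^{j_0}$ either vanishes or has all its roots in $B_{L'}$. For
$n\geq2$, we have $\delta C\in\bigwedge^2\mathcal H$ by induction. Hence there is an
$h\in\mathcal H$ such that $\xi:=C-h$ satisfies
$\delta\xi\in\mathcal C\wedge\mathcal H$. The component of the co-Jacobi identity in
$\mathcal C\otimes\bigwedge^2(\mathcal H/\mathcal C)$ now shows that
\begin{equation}\label{eq:xi}
\delta\xi\equiv\sum_{b\in B_{L'}}\langle b,q\rangle\wedge c_b
\pmod{\textstyle\bigwedge^2\mathcal C},\qquad c_b\in\mathcal C.
\end{equation}

Extend the order of vanishing $\ord_b\colon\Lf_1(K(q))\to\Q$ by zero to higher
weights. We claim that $\ord_b\wedge\Sp_b$ annihilates the cobracket of every
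correlator of weight $n$. For $n=2$, this is the vanishing of the tame symbol on
$f\wedge(1-f)$. For $n\geq3$, normalize the entries so that their values at $b$ are
finite and not all equal. The terms of \eqref{eq:cob} with a factor of weight one
are
\[
\sum_{i=0}^n\langle x_i,x_{i+1}\rangle\wedge
\bigl(\langle\dots,\widehat{x_{i+1}},\dots\rangle-
\langle\dots,\widehat{x_i},\dots\rangle\bigr).
\]
If $\ord_b\langle x_i,x_{i+1}\rangle\neq0$, then $x_i(b)=x_{i+1}(b)$, so the two
correlators in parentheses have the same specialization. This proves the claim.

Applying $\ord_b\wedge\Sp_b$ to \eqref{eq:xi} gives $c_b=0$ for every $b$. Thus
$\delta\xi\in\bigwedge^2\mathcal C$, and $\delta(\xi-\Sp_0\xi)=0$. By (F3), we have
$\xi\in\mathcal C$.
\end{proof}

\subsection{CMZVs as integrals from $1$ to ${\rm e}^{2\pi{\rm i}/p}$}

The points $1$ and $\zeta$ are congruent modulo every prime above $p$. The next
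argument imitates the way Frobenius forces the higher $K$-groups of a finite field
to be torsion.

\begin{Lemma}\label{lem:frob}
Let $W\subset\mathcal Z(M)$ be spanned by the classes of the integrals
$I(1;b_1,\dots,b_n;\zeta)$, with $n\geq1$ and $b_i\in B_{L'}$. Then
$\mathcal Z(L)\subset W$.
\end{Lemma}

\begin{proof}
Let $a_0,\dots,a_n\in B_L$ be not all equal. Since $\mu_L\cap\mu_p=\{1\}$, the
numbers $a_i\zeta^{j_i}$ are not all equal either. Apply $\Sp_\zeta-\Sp_1$ to
Lemma~\ref{lem:fib}, and then use (F1). The constant drops out, and
$\langle b_1,\dots,b_n,q\rangle$ becomes the class of $I(1;b_1,\dots,b_n;\zeta)$.
This also holds when every $b_i$ is $1$, since $\Sp_1\langle1,\dots,1,q\rangle=0$.
We obtain
\[
\langle a_0\zeta^{j_0},\dots,a_n\zeta^{j_n}\rangle\equiv
\langle a_0,\dots,a_n\rangle\pmod W.
\]
Summing over the $p^{n+1}$ choices of $(j_0,\dots,j_n)$ and using \eqref{eq:dist},
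we find
\[
\langle a_0^p,\dots,a_n^p\rangle\equiv p^n\langle a_0,\dots,a_n\rangle\pmod W.
\]
The map $a\mapsto a^p$ permutes $B_L$, say with order $f\geq1$. Iterating $f$ times
gives $(p^{nf}-1)\langle a_0,\dots,a_n\rangle\in W$, and $p^{nf}\neq1$.
\end{proof}

\subsection{Freeness of the $p$-adic valuation}

Let $\ff$ be the free Lie algebra on letters $e_b$, $b\in B_{L'}$. Let $T:=U(\ff)$
be the free associative algebra, with augmentation ideal $T_+$. We use the motivic
fundamental groupoid of $\mathbb G_m\smallsetminus\mu_{L'}$, based at the point
$\zeta$ and at the unit tangent vector at $1$ \cite{DG,Gsym}. In the de Rham
realization, the enveloping space of each of its path torsors is the completion
of~$T$. The motivic Lie algebra acts on these spaces through $\fg(M)$, compatibly
with coproducts and with composition of paths. For $x\in\fg(M)$, this action has the
following description.

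On loops at $1$, the element $x$ acts by a derivation $D'_x$ of $\ff$. This
derivation depends only on the image of $x$ in $\fg(L')$, and it annihilates the
local monodromy $e_1$. On paths from $1$ to $\zeta$, we denote the action by
$x\circ u$. The element $\psi_x:=x\circ1$ lies in $\ff$, and its coefficients are the
values of $x$ on the classes of the $I(1;b_1,\dots,b_n;\zeta)$. So
Lemma~\ref{lem:frob} says that
\begin{equation}\label{eq:stab}
\psi_x=0\quad\Longrightarrow\quad x\text{ maps to zero in }\fg(L).
\end{equation}
By composition of paths, $x$ acts on loops at $\zeta$ by the derivation
$D_x:=\ad\psi_x+D'_x$, and
\begin{equation}\label{eq:act}
x\circ u=\psi_xu+D'_xu=D_xu+u\psi_x,\qquad D_xe_1=[\psi_x,e_1].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Put $v:=(p-1)v_p$, so that $v(1-\zeta)=1$. As $p\nmid L'$, the nonzero differences
of elements of $B_{L'}$ are units at $p$. So is $\zeta-b$ for
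$b\in B_{L'}\smallsetminus\{1\}$. Hence $v$ maps to zero in $\fg(L')$, and
\[
\psi_v=e_1.
\]

Let $\fn$ be the kernel of the projection $\fh*\Q v\to\fh$. It is the free Lie
algebra on the graded vector space $\ad(U(\fh))v\cong U(\fh)$, because the semidirect
product of that free Lie algebra with $\fh$ has the universal property of
$\fh*\Q v$. The ideal $\fn$ maps to zero in $\fg(L')$, while $\fh$ injects into
$\fg(L)$. It therefore suffices to prove that $y\mapsto\psi_y$ is injective on $\fn$.

For $y\in\fn$ we have $D'_y=0$, and so $y\circ u=\psi_yu$. For any $x\in\fh*\Q v$,
formula \eqref{eq:act} gives
\[
\psi_{[x,y]}=x\circ\psi_y-y\circ\psi_x=D_x\psi_y.
\]
In particular, $\psi\colon\fn\to\ff$ is a homomorphism of graded Lie algebras. It
sends $\ad(u)v$ to $D_ue_1$, where $u\mapsto D_u$ is the induced action of $U(\fh)$.
Let $\fv$ be its image. By the Shirshov--Witt theorem \cite[Chapter~2]{Reu}, a graded
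subalgebra of a free Lie algebra is free on homogeneous generators. So the
surjection $\fn\to\fv$ is an isomorphism as soon as it is injective on
abelianizations. It remains to show that
\begin{equation}\label{eq:goal}
u\in U(\fh),\quad D_ue_1\in[\fv,\fv]\quad\Longrightarrow\quad u=0.
\end{equation}
This is a linear form of a familiar fact about coverings of infinite degree: loops
around distinct punctures are independent in homology. We prove it by Fox calculus.

Define $\theta\colon U(\fh)\to T$ by $\theta(u):=u\circ1$. Each operator
$x\circ{}$ is a coderivation of $T$, so $\theta$ is a morphism of coalgebras.
By \eqref{eq:act}, we have $D_x(\ad(w)e_1)=\ad(x\circ w)e_1$ for all $w\in T$. Hence
$D_ue_1=\ad(\theta(u))e_1$. In Sweedler's notation, the Hopf algebra identity
$we_1=\sum(\ad(w_{(1)})e_1)w_{(2)}$ now yields
\[
\theta(u)e_1=\sum(D_{u_{(1)}}e_1)\,\theta(u_{(2)})\equiv D_ue_1\pmod{\fv T_+}.
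\]
Suppose that $D_ue_1\in[\fv,\fv]$. Then $\theta(u)e_1$ lies in
$\fv T_+=\bigoplus_b\fv Te_b$, and therefore
\begin{equation}\label{eq:theta}
\theta(u)\in\fv T.
\end{equation}

The subspace $\fv T$ is a coideal, so $\bar\theta\colon U(\fh)\to T/\fv T$ is a
morphism of connected graded coalgebras. A nonzero element of least weight in its
kernel would be primitive, hence an element $x\in\fh$. By the
Poincar\'e--Birkhoff--Witt theorem, $\psi_x\in\ff\cap\fv T=\fv$. So $\psi_x=\psi_y$
for some $y\in\fn$. By \eqref{eq:stab}, the element $x-y$ maps to zero in $\fg(L)$.
So does $y$, and hence so does $x$. This contradicts the injectivity of
$\fh\to\fg(L)$. Thus $\bar\theta$ is injective, and \eqref{eq:theta} proves
\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DI}\,(a)]
Let $p_1<\dots<p_s$ be the elements of $S$, and put
$M_i:=\prod_{j\leq i}\lcm(1,\dots,p_j)$, with $M_0:=1$. We show by induction on $i$
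that the images of $v_{p_1},\dots,v_{p_i},\sigma_3,\sigma_5,\dots$ freely generate a
subalgebra of $\fg(M_i)$.

By Brown's theorem \cite{Brown}, $\fg(1)$ is free, and its abelianization is dual to
the span of the motivic $\zeta(3),\zeta(5),\dots$. The images of the $\sigma_k$ form a
basis of this abelianization, so they are free generators. This settles $i=0$.

For $i\geq1$, let $\fh\subset\fg(M_i)$ be generated by the images of
$v_{p_1},\dots,v_{p_{i-1}}$ and the $\sigma_k$. These generators satisfy no relation
in $\fg(M_{i-1})$. So $\fh$ is free on them and injects into $\fg(M_{i-1})$. Every
prime factor of $M_{i-1}$ is smaller than $p_i$. Theorem~\ref{thm:free}, with
$L=M_{i-1}$ and $p=p_i$, completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DI}\,(b)]
The free Lie algebra $\mathfrak m(N)$ of Deligne--Goncharov \cite{DG}, which maps
onto $\fg(N)$, has $\dim\fg(N)_1$ generators of weight one. In each weight $k\geq2$,
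it has $\dim K_{2k-1}(\Q(\mu_N))\otimes\Q$ generators. For odd $L$, we have
$\Q(\mu_{2L})=\Q(\mu_L)$. Moreover, $1+b=(1-b^2)/(1-b)$ for
$b\in\mu_L\smallsetminus\{1\}$, so the only new number of weight one at level $2L$
is $2$. Thus $\mathfrak m(2L)$ is isomorphic to the free product of $\mathfrak m(L)$
and a line of weight one.

If $L$ is sharp, lift a set of homogeneous free generators of
$\fg(L)=\mathfrak m(L)$ to $\fg(2L)$. The lifts generate a subalgebra $\fh$ that maps
isomorphically onto $\fg(L)$. Theorem~\ref{thm:free} with $p=2$ embeds $\fh*\Q v_2$
in $\fg(2L)$. So $\dim\fg(2L)_k\geq\dim\mathfrak m(2L)_k$ in every weight $k$, and
the surjection $\mathfrak m(2L)\to\fg(2L)$ is an isomorphism.
\end{proof}

\end{document}
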